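\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\sH}{\mathsf H}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{\sc Absolutely continuous spectrum of high-contrast random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three-dimensional composite in which soft inclusions of independent random sizes, each enclosed in a rigid shell, are embedded in a stiff matrix at the critical contrast. Consider a compact interval that avoids the resonances of the inclusions and on which the Zhikov function is positive. We prove that, for every sufficiently small cell size, the spectrum of the composite almost surely covers this interval and is purely absolutely continuous there. A non-degeneracy condition is assumed, which holds automatically in the first band. Thus the pass bands predicted by homogenisation consist of extended states of the random medium itself.
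\end{abstract}

\section{Introduction}

Soft inclusions of size $\e$ and stiffness $\e^2$ in a stiff matrix resonate at frequencies of order one. For periodic arrangements Zhikov \cite{Zh00} showed that the resulting dispersion is governed by one function $\beta(\lambda)$: waves pass where $\beta>0$ and are blocked where $\beta<0$. Cherdantsev, Cherednichenko and Vel\v{c}i\'c \cite{CCV19} carried this theory over to random media, and raised the question of which types of spectral behaviour occur once periodicity is lost.

Later work has identified the limit of the spectra in the whole space \cite{CCV21} and provided error estimates \cite{BDG25}. These results describe the spectrum as a set, and describe waves over bounded distances. They do not decide whether, for a fixed $\e>0$, a wave in a pass band travels to infinity or is eventually trapped by the disorder. The results on spectral type known to us are all on the side of trapping. Capoferri and T\"aufer \cite{CT25} prove Anderson localisation near band edges, and \cite{AFJQU26} proves it for resonator crystals.

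Here we prove delocalisation (Theorem \ref{main}). The inclusions are those of \cite[Section 7.3]{CCV19}, one per cell and of random size, with one modification: each is enclosed in a rigid shell. The shell leaves the Zhikov function unchanged. It makes the response of an inclusion exactly scalar, which for a bare inclusion is true only to leading order in $\e$. Our proof uses this exactness, and we make no claim for bare inclusions, for resonant frequencies or for band edges. We know of no earlier published proof of absolutely continuous spectrum for a continuum wave operator with independent, identically distributed disorder throughout space.

The closest earlier result is the theorem of OpenAI \cite{OAI26} on the nearest-neighbour Anderson model with weak uniform disorder, in a fixed energy window. It was preceded by finite-time diffusion results \cite{ESY07,BDH25}. That theorem does not apply here. Our composite reduces to a lattice operator with hopping of infinite range, at an energy whose distance to the band edge is no larger in order than the disorder. Its potential is not uniformly distributed and depends non-linearly on the frequency.

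Our proof is self-contained, but its architecture is that of \cite{OAI26}. The potential is revealed digit by digit against a self-consistent damping. One controls the entrywise square of the resolvent, its fourth moments (as in \cite{BDH25}) and the electrical network given by the Ward identity. Rare defects are treated as perturbations of low rank, and a spectral cut leads to absolute continuity. The network is compared across scales by the elimination martingale of Kyng and Sachdeva \cite{KS16}. Three features are particular to the present treatment. The initial estimates are made at the band edge. The digits are smooth, which accommodates non-uniform laws and lets one remove a defect by a one-parameter averaging. Finally, the construction has finite range of dependence, so that a multiscale analysis in the manner of \cite{vDK89} suffices.

The paper is organised as follows. In Section \ref{s2} we state the theorem and pass to a lattice operator. Section \ref{s3} introduces partially revealed media. In Section \ref{s4} we estimate the effect of revealing more of the disorder, and in Section \ref{s5} we iterate over all scales. The theorem is proved in Section \ref{s6} and illustrated in Section \ref{s7}.

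We close with some notation. Constants $c,C>0$ do not depend on $\e$, $\lambda$ or the scale, unless stated otherwise, and $\e$ is always small. On $\Z^3$ we use the maximum norm, and $Q(x,R)$ is the cube of radius $R$ about $x$. We write $e_x$ for the coordinate vectors, $\|\cdot\|$ for the $\ell^2$ or operator norm, and $\|\cdot\|_p$ for the $\ell^p$ norm. From Section \ref{s3} to Section \ref{s6}, $-\Delta$ is the lattice Laplacian. Quadratic forms are identified with their matrices, and $\Sp$ denotes the spectrum.

\section{Problem formulation and auxiliary statements}\label{s2}

\subsection{The composite}

Let $Y=[0,1)^3$, let $Y_1$ be a bounded Lipschitz domain, and set $Y_{1,r}=y^{\rm c}+rY_1$ for $r\in[r_1,r_2]$, where $0<r_1<r_2$ and $y^{\rm c}\in Y$. Let $Y_2$ be a Lipschitz domain, compactly contained in the interior of $Y$, that contains all $\overline{Y_{1,r}}$. We suppose that $Y\setminus\overline{Y_2}$ and $Y_2\setminus\overline{Y_{1,r}}$ are connected. The sizes $r_x$, $x\in\Z^3$, are independent, with a common density that is bounded above and below by positive constants on $[r_1,r_2]$ and vanishes elsewhere.

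The soft phase $S_0^\e$ is the union of the inclusions $\e(x+Y_{1,r_x})$. The shells are the sets $\e(x+Y_2\setminus\overline{Y_{1,r_x}})$, and the rest of $\R^3$ is the matrix $S_1^\e$. For a positive definite symmetric matrix $A_1$, consider the form
\[
\int_{S_1^\e}A_1\nabla u\cdot\nabla u+\e^2\int_{S_0^\e}|\nabla u|^2
\]
on functions $u\in W^{1,2}(\R^3)$ that are constant on each shell. It generates a self-adjoint operator $\cA^\e$ in the $L^2$-closure of its domain.

Let $\Sigma$ be the union over $r\in[r_1,r_2]$ of the Dirichlet spectra of $Y_{1,r}$. For $\lambda\notin\Sigma$ let $v_r\in W_0^{1,2}(Y_{1,r})$ solve $-\Delta v_r=\lambda v_r+1$, and put
\[
b(r,\lambda)=\lambda^2\int_{Y_{1,r}}v_r,\qquad \beta(\lambda)=\lambda+\E\,b(r_0,\lambda).
\]
This is the stochastic Zhikov function of \cite{CCV19}.

\begin{assumption}\label{ass}
The set $I\subset(0,\infty)\setminus\Sigma$ is a compact interval on which $\beta>0$, and $\partial_rb\ne0$ on $[r_1,r_2]\times I$.
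\end{assumption}

\begin{theorem}\label{main}
Under Assumption \ref{ass} there is $\e_0>0$ such that for every $\e\in(0,\e_0)$, almost surely, $I\subset\Sp\cA^\e$ and the spectrum of $\cA^\e$ in $I$ is purely absolutely continuous.
\end{theorem}

\subsection{Reduction to a lattice operator}

We dilate space by $\e^{-1}$, and let $f_x$ be the multiple of the indicator of the $x$th shell that has unit integral. The next lemma expresses the resolvent through a frequency-dependent capacitance operator, {\it cf.} \cite{ALMQV26}.

\begin{lemma}\label{red}
There are bounded operators $H(z)$ on $\ell^2(\Z^3)$, analytic in $z$ near $I$ uniformly in the realisation, with the following properties.
\begin{enumerate}
\item For $\Im z>0$ one has $\langle(\cA^\e-z)^{-1}f_x,f_y\rangle=\e^2H(z)^{-1}_{xy}$ and $-\Im H(z)\ge c\e^2\Im z$.
\item The cyclic subspace generated by all the $f_x$ contains the spectral subspace of $\cA^\e$ for $I$.
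\item For $\lambda\in I$ one has $H(\lambda)=H_0-E+V$, where
\[
E=\e^2\beta(\lambda)+O(\e^4),\qquad V_x=-\e^2\bigl(b(r_x,\lambda)-\E\,b(r_0,\lambda)\bigr).
\]
Here $H_0$ is a convolution with $|H_0(x,y)|\le Ce^{-c|x-y|}$, whose symbol $h$ is real and even and satisfies $h(p)\asymp|p|^2$ on $[-\pi,\pi]^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Dirichlet operator in the matrix is positive definite, by the Friedrichs inequality. Hence for small $\zeta$ the equation $-\nabla\cdot A_1\nabla u=\zeta u$ has a unique solution with prescribed values $(u_x)\in\ell^2$ on the shells. Its energy defines a convolution $\mathcal C(\zeta)$, whose symbol $c(p,\zeta)$ is even in $p$ and analytic near $\mathbf T^3\times\{0\}$. The Poincar\'e inequality on pairs of adjacent cells and an obvious test function give $c(p,0)\asymp|p|^2$. Also $c(0,\zeta)=-\zeta|Y\setminus Y_2|+O(\zeta^2)$.

Inside the $x$th inclusion the solution is $u_x(1+zv_{r_x})$. Eliminating the matrix and the inclusions therefore leaves
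\begin{equation}\label{Hz}
H(z)=\mathcal C(\e^2z)-\e^2\bigl(z|Y_2|+b(r_x,z)\bigr).
\end{equation}
The form $-\Im H(z)$ equals $\e^2\Im z$ times the squared $L^2$-norm of the solution. This proves 1. Claim 3 follows with $h=c(\cdot,\e^2\lambda)-c(0,\e^2\lambda)$.

If $f$ is orthogonal to the cyclic subspace, then $(\cA^\e-z)^{-1}f$ vanishes on all shells. It then coincides with the resolvent of the decoupled Dirichlet problem applied to $f$, and the latter is analytic near $I$. This proves 2.
\end{proof}

\section{Partially revealed media}\label{s3}

\subsection{Probability framework}

Until Section \ref{s6} we fix $\lambda\in I$ and write $H=H(\lambda)$. The centred variable $\e^{-2}V_x$ has a density bounded above and below on its supporting interval $[a_1,a_2]$.

Let $\Xi=\sum_{n\ge1}2^{-n}U_n$, where the \emph{digits} $U_n$ are independent and uniform on $[-1,1]$. The law of $\Xi$ has a bounded density. It also has finite Fisher information, because it contains a convolution of three uniform laws as a factor. For a small fixed $\sigma>0$ there is a two-valued variable $Z\in[a_1+\sigma,a_2-\sigma]$ such that $Z+\sigma\Xi$ has the same mean and variance as $\e^{-2}V_x$. The law of $\e^{-2}V_x$ dominates a fixed multiple $\varrho\in(0,1)$ of the law of $Z+\sigma\Xi$.

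On an enlarged probability space we may thus assign independent types to the sites. With probability $\varrho$ a site has type 1 and $\e^{-2}V_x=Z_x+\sigma\Xi_x$. Otherwise it has type 0. Conditioning on the type changes neither the mean nor the variance of $V_x$.

Let $m_*=\int(h(p)-E-i0)^{-1}dp$, with normalised measure on the torus. By the Morse lemma the density of states of $h$ is $\sqrt t$ times a smooth positive function for small $t>0$. Hence $|m_*|\le C$ and $\Im m_*\asymp\e$. \emph{From now on we multiply $H$ by $\Im m_*$} without changing notation, and set $m^\circ=m_*/\Im m_*$. The variance of $V_x$ becomes $s_*\asymp\e^6$. At a site of type 1, once $Z_x$ and $n$ digits are known, the conditional variance is $4^{-n}s_0$ with $s_0\asymp s_*$.

A \emph{state} declares each site closed or active. At a \emph{closed} site $V_x$ is fully revealed. At an \emph{active} site it is partially revealed, and its conditional variance $s$ is called the \emph{level}. An active site also carries a number $m_x$ with $|m_x-m^\circ|\le1/2$. The operator $\sH$ of the state is obtained from $H$ by replacing $V_x$, at each active site, by its conditional expectation minus $sm_x$. Thus $-\Im\sH=\gamma$ is diagonal, with $\gamma_x=s\Im m_x\in[s/2,3s/2]$ at active sites.

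All our decisions will depend only on variables already revealed, so the unrevealed digits stay conditionally independent and uniform. In the \emph{initial state} all sites are active, with $s=s_*$ and $m_x=m^\circ$. Its inverse is denoted by $G^\circ$.

\subsection{Definition and basic properties}

A \emph{system} is an invertible restriction of the operator of a state to a cube. Its inverse $G$ is complex symmetric and satisfies the Ward identity
\begin{equation}\label{ward}
G^*\gamma G=G\gamma G^*=\Im G,\qquad\text{whence}\qquad\|\gamma^{1/2}G\gamma^{1/2}\|\le1.
\end{equation}
Let $A$ be a set of active sites of the same level $s$. Put $c_{xy}=\gamma_x\gamma_y|G_{xy}|^2$ and $\pi_x=\sum_yc_{xy}=\gamma_x\Im G_{xx}$. For real $u,f$ supported in $A$ define
\[
\cE(u)=\frac12\sum_{x,y}c_{xy}(u_x-u_y)^2=\sum_{x\in A}\pi_xu_x^2-\sum_{x,y\in A}c_{xy}u_xu_y,
\]
\[
g=\cE^{-1},\qquad\Gamma(f)=g(f)-\sum_{x\in A}\frac{f_x^2}{\pi_x}.
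\]
Thus $\cE$ is the energy of an electrical network that is grounded outside $A$. The Neumann series shows that $\Gamma_{xy}\ge c_{xy}/(\pi_x\pi_y)$, and that $g$ and $\Gamma$ decrease when $A$ shrinks. We also set
\[
\iota=\max_{x\in A}\,s\sum_{y\in A}|G_{xy}|^4,\qquad W=(sG_{xy}^2)_{x,y\in A}.
\]
All these objects depend only on the block $G_{AA}$ and on the $m_x$. In Section \ref{s6} the sites of $A$ will carry some additional fixed damping. It is counted in \eqref{ward} and treated as a separate grounded vertex, and nothing in Section \ref{round_sec} changes.

\begin{lemma}\label{init}
In the initial state, with $A=\Z^3$, one has $|G^\circ_{xy}|\le C/\e$, $|G^\circ_{00}-m^\circ|\le C\e$, $\iota\le\e$, $\|W\|\le\e$ and $g\le Cs_*^{-1}+(-\Delta)^{-1}$.
\end{lemma}

\begin{proof}
Before the multiplication by $\Im m_*$, the inverse is the convolution $R$ with symbol $(h-\zeta)^{-1}$, where $\zeta=E+O(\e^4)$ and $\Im\zeta\asymp\e^5$. One has $|R_x|\le\int|h-\zeta|^{-1}\le C$. The function $\zeta\mapsto\int(h-\zeta)^{-1}$ is $\frac12$-H\"older near $0$ in the closed upper half-plane, so $|R_0-m_*|\le C\e^2$. This gives the first two bounds. We claim that
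\begin{equation}\label{cross}
\int\frac{dp}{|h(p)-\zeta|\,|h(p+\vartheta)-\zeta|}\le\frac{C\log^2\e}{|\vartheta|}.
\end{equation}
We may assume that $p$ and $\vartheta$ are small, since otherwise one factor is bounded. The function $\Phi=(h(p+\vartheta)-h(p))/|\vartheta|$ increases at a uniform rate in the direction of $\vartheta$. So $\Phi$ and the two transverse components of $p$ serve as coordinates. For fixed $\Phi$, the function $h$ is uniformly convex in the transverse variables, because $\nabla h$ is small. For such a function of two variables the set $\{|h-\Re\zeta|\le\alpha\}$ has area $O(\alpha)$. Hence the set where the two factors in \eqref{cross} are at most $\alpha$ and $\alpha'$ has volume $O(\alpha\alpha'/|\vartheta|)$. Dyadic summation proves the claim.

By \eqref{cross} and Parseval's identity, $\sum|R_x|^4\le C\log^4\e$, so $\iota\le C\e^2\log^4\e$.

The symbol of $W$ is $O(\e^4)$ times $\int(h(p)-\zeta)^{-1}(h(p+\vartheta)-\zeta)^{-1}dp$. For $|\vartheta|\ge c$ we use \eqref{cross}. For small $\vartheta$ the integral equals $\int_0^1\int(h_t-\zeta)^{-2}dp\,dt$, where $h_t=(1-t)h+th(\cdot+\vartheta)$. The H\"older bound for $h_t$ and Cauchy's estimate show that it is $O((\Im\zeta)^{-1/2})$. Thus $\|W\|\le C\e^{3/2}$.

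Finally, the symbol of $\cE$ is $\pi_0(1-\phi(\vartheta))$, where $\phi$ is the characteristic function of the probability distribution proportional to $|R_x|^2$. Since $\sum|R_x|^2\asymp\e^{-4}$, the bound \eqref{cross} gives $\phi\le1/2$ for $|\vartheta|\ge\e^{7/2}$. The inequality $1-\phi(n\vartheta)\le n^2(1-\phi(\vartheta))$ now yields $1-\phi\ge c\min(1,\e^{-7}|\vartheta|^2)$. As $\pi_0\asymp\e^6$, the bound on $g$ follows.
\end{proof}

A large constant $q$ will be chosen in Section \ref{s5}, and $\delta$ will denote a parameter that is small in terms of $q$. We work under the \emph{standing conditions}
\begin{equation}\label{stand}
\delta\ge s^{1/10},\qquad|A|\le\delta^{-q/8},\qquad|G_{xy}-G^\circ_{xy}|\le\tfrac13\quad(x,y\in A).
\end{equation}
They are checked in Section \ref{s5} for every system that we use. They imply $\pi_x\asymp s$ and $|G_{xy}|,|m_x|\le M:=C/\e$ on $A$, where $\sqrt sM^2\le Cs^{1/6}\le\delta$.

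\begin{definition}
A system is \emph{$\delta$-regular} on $A$ if
\begin{gather*}
{\rm(R1)}\ \ \iota\le\delta^2,\qquad{\rm(R2)}\ \ \|(G_{xx}-m_x)_{x\in A}\|_q\le\delta^{3/4},\qquad{\rm(R3)}\ \ \|W\|\le\delta^{1/4},\\
{\rm(R4)}\ \ \Gamma(f)\le\delta^{1/4}s^{-1}\|f\|^2+\delta^3\|f\|_1^2\quad\text{for all }f.
\end{gather*}
\end{definition}

Regularity passes to subsets of $A$. We record two elementary facts. The Sobolev inequality gives $\langle f,(-\Delta)^{-1}f\rangle\le C\|f\|_1^{4/3}\|f\|^{2/3}$, so for $a,t>0$
\begin{equation}\label{sob}
a\langle f,(-\Delta)^{-1}f\rangle\le ts^{-1}\|f\|^2+Ca^{3/2}(s/t)^{1/2}\|f\|_1^2.
\end{equation}
Next, for a $\delta$-regular system and $d\ge0$, the inequality $\langle f,u\rangle^2\le g(f)\cE(u)$ with $f=du$ gives
\begin{equation}\label{hardy}
\sum_xd_xu_x^2\le\bigl(Cs^{-1}\|d\|_\infty+\delta^3\|d\|_1\bigr)\cE(u).
\end{equation}

\begin{lemma}\label{crit}
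Suppose that $\iota\le\delta^4$, $\max_A|G_{xx}-m_x|\le\delta$, $\|W\|\le\delta$ and $g(f)\le Cs^{-1}\|f\|^2+\delta^4\|f\|_1^2$. Then the system is $\delta$-regular, and moreover
\begin{equation}\label{slack}
\Gamma(f)\le C\delta^{1/2}s^{-1}\|f\|^2+C\delta^{7/2}\|f\|_1^2.
\end{equation}
\end{lemma}

\begin{proof}
Only \eqref{slack} needs proof. We use $\Gamma=\pi^{-1}c\pi^{-1}+\pi^{-1}c\,g\,c\pi^{-1}$. The first matrix has entries $O(|G_{xy}|^2)$. Its entries with $|G_{xy}|^2\le\delta^{7/2}$ contribute $C\delta^{7/2}\|f\|_1^2$, and the others have row sums at most $C\iota\delta^{-7/2}s^{-1}$. For the second matrix, note that $f'=c\pi^{-1}f$ satisfies $\|f'\|_1\le\|f\|_1$ and $\|f'\|^2\le Cs\iota\|f\|_1^2$.
\end{proof}

\section{Revealing the disorder}\label{s4}

In this section $X\prec Y$ means $X\le C|\log\delta|^CY$. An event holds \emph{with overwhelming probability} if its conditional probability, given what has been revealed, is $1-O(\delta^n)$ for every $n$.

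\subsection{One round}\label{round_sec}

A \emph{round} on $A$ is one of the following operations.
\begin{itemize}
\item A \emph{digit round} reveals one digit at each site of $A$, so that the level becomes $s/4$. It replaces $m_x$ by a number $m_x'$, chosen beforehand, with $|m'_x-G_{xx}|\le\delta$.
\item A \emph{closing round} closes a subset of $A$ chosen beforehand.
\item The \emph{first round} starts from the initial state. Given the types, it closes the sites of type 0 and reveals $Z_x$ at the others.
\end{itemize}
In the last two cases $m'_x=m_x$. In all cases the diagonal entry at $z$ changes by $d_z=\xi_z+sm_z-s_zm_z'$, where $s_z$ is the new level, equal to zero if $z$ is closed. The $\xi_z$ are independent and centred, with $|\xi_z|\le C\sqrt s$ and variance $\tau_z=s-s_z$. Primes will denote objects after the round, on the part of $A$ that remains active.

\begin{proposition}\label{round}
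Apply a round to a $\delta$-regular system, and let $\omega=\delta^{2/5}$. With overwhelming probability:
\begin{enumerate}
\item $|G'_{xy}-G_{xy}|\le\delta^{2/3}$ for $x,y\in A$;
\item $\Gamma'(f)\le(1+\omega)\Gamma(f)+C\omega s^{-1}\|f\|^2$;
\item after a digit round, {\rm(R1)--(R3)} hold with $4\delta/5$ in place of $\delta$; after any other round, {\rm(R1)--(R4)} hold with $2\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We update the sites one at a time in uniformly random order, which does not affect the outcome. Let $G$ be the current inverse, $G^{\rm in}$ the inverse at the start, and $A_t$ the set of sites of $A$ not yet closed. Sums over $z$ run over the sites not yet updated. Updating $z$ has the effect
\begin{equation}\label{kick}
G_{xy}\mapsto G_{xy}-w_zG_{xz}G_{zy},\qquad w_z=\frac{d_z}{1+d_zG_{zz}}.
\end{equation}

We use the matrix Freedman inequality \cite{Tr11}. It states that an $n_1\times n_2$ matrix martingale with increments of norm at most $R$ reaches norm $t$, while both predictable quadratic variations have norm at most $v^2$, with probability at most $(n_1+n_2)\exp(-t^2/(2v^2+2Rt/3))$. Let $X_z$ be the increment that a matrix would receive if $z$ came next. Suppose that, up to a stopping time,
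\[
\Bigl\|\sum_z\E X_z\Bigr\|\le a,\qquad\|X_z\|\le v,\qquad\Bigl\|\sum_z\E X_zX_z^*\Bigr\|+\Bigl\|\sum_z\E X_z^*X_z\Bigr\|\le v^2.
\]
We call $a$ the \emph{drift} and $v^2$ the \emph{variance}. Each of $n$ remaining sites comes next with probability $1/n$, and $\sum_{n\le|A|}1/n\prec1$. So with overwhelming probability all partial sums of the increments are $\prec a+v$. In Steps 1--4 the bound on $\|X_z\|$ is contained in the variance estimate, which uses only $|w_z|\le C\sqrt s$.

Let $h_x=G_{xx}-G^{\rm in}_{xx}$. We stop as soon as one of the following bounds fails:
\begin{gather*}
\max_{A\times A}|G-G^{\rm in}|\le\delta^{2/3},\qquad\|h\|_{\ell^q(A_t)}\le\delta^{3/4},\qquad\|W|_{A_t}\|\le2\delta^{1/4},\\
\iota_x:=s\sum_{y\in A_t}|G_{xy}|^4\le2\delta^2\ \ (x\in A),\qquad|\widehat\cE-\cE_0|\le\delta^{1/4}\cE_0.
\end{gather*}
The forms $\widehat\cE$ and $\cE_0$ are defined in Step 3. We shall improve all five bounds, so that with overwhelming probability no stopping occurs.

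Expanding $w_z$ gives $\E w_z=\tau_z(m_z-G_{zz})+s_z(m_z-m_z')+O(s^{3/2}M^2)$. Hence, before stopping,
\begin{equation}\label{w}
|w_z|\le C\sqrt s,\qquad\E|w_z|^2=\tau_z+O(s\delta),\qquad\E w_z=s\alpha_z,\quad\|\alpha\|_q\le C\delta^{3/4}.
\end{equation}
By \eqref{ward}, $s\sum_{y\in A_t}|G_{xy}|^2\le C$ for $x\in A$, and $\|sG_{A_tA_t}\|\le C$. Therefore the rows of $D=G\operatorname{diag}(s\alpha)G$ satisfy
\begin{equation}\label{D}
|D_{xy}|\le C\delta^{3/4},\qquad s\sum_{y\in A_t}|D_{xy}|^2\le C\delta^{3/2}.
\end{equation}
We also note a consequence of the Cauchy--Schwarz inequality and the bound on $\iota_x$:
\begin{equation}\label{T}
\max_z|T_z|^2+s\sum_z|T_z|^2\le Ce\quad\Longrightarrow\quad s\sum_z|G_{xz}|^2|T_z|^2\le C\delta e.
\end{equation}

\emph{Step 1: entries.} The entry $G_{xy}$ has drift $C\delta^{3/4}$ by \eqref{D}, and variance $Cs\sum_z|G_{xz}|^2|G_{zy}|^2\le C\delta^2$. It therefore changes by $\prec\delta^{3/4}$.

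The drift of the vector $h$ is $-W\alpha$. The row and column sums of $|W|$ are bounded, so interpolation gives $\|W\|_{\ell^q\to\ell^q}\le C\delta^{1/(2q)}$. Hence $\|h\|_q\prec\delta^{3/4+1/(2q)}+|A|^{1/q}\delta=o(\delta^{3/4})$.

\emph{Step 2: the matrix $W$.} We freeze the rows and columns of closed sites. The increment of $W_{xy}$ is $-2w_zsG_{xy}G_{xz}G_{zy}+w_z^2sG_{xz}^2G_{zy}^2$.

The first term has drift $C\delta^{3/4}$, by \eqref{D} and the Schur test. Applied to a vector $u$, it gives $-2w_zG_{xz}T_{xz}$, where $T_{xz}=s\sum_yG_{xy}u_yG_{yz}$. Now \eqref{T} applies with $e=s\sum_y|G_{xy}|^2|u_y|^2$, and summation over $x$ gives variance $C\delta$. The increments are symmetric matrices, so one of the two variances suffices.

The second term has drift $C\|W\|^2\le C\delta^{1/2}$ and variance $Cs\delta^2$. So $W$ changes by $\prec\delta^{1/2}$.

\emph{Step 3: the network.} Split each $z\in A$ into vertices $z^-$ and $z^+$, of weights $\tau_z\Im m_z$ and $s_z\Im m_z$, omitting vertices of weight zero. An update of $z$ applies \eqref{kick}, deletes $z^-$, and multiplies the weight of $z^+$ by $1+O(\delta^{3/4})$.

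Let $i,j$ range over the current vertices, including the grounded ones, and write $\gamma_i$ for their weights. Let $\cE_t(u)=\frac12\sum\gamma_i\gamma_j|G_{ij}|^2(u_i-u_j)^2$, and let $\cE_0$ be this form at the start. With $\bar f$ denoting the total charge at each site, the Neumann series gives
\begin{equation}\label{split}
\cE_0^{-1}(f)=\sum_i\frac{f_i^2}{\gamma_i\Im G^{\rm in}_{ii}}+\Gamma(\bar f)\le C\sum_i\frac{f_i^2}{\gamma_i}+\delta^3\|f\|_1^2.
\end{equation}

When $z$ is updated, let $\bar u$ be the mean of $u$ with respect to the weights $p_j=\gamma_j|G_{zj}|^2$, whose sum is $\Im G_{zz}$. Put $v_z=\sum p_j(u_j-\bar u)^2$. Define $\widehat\cE$ as $\cE_t$ plus the sum of the squares $\gamma_{z^-}\Im G_{zz}\,(u_{z^-}-\bar u)^2$ recorded at the updates made so far.

Let $e_i=\sum_j\gamma_j|G_{ij}|^2(u_i-u_j)^2$, and let $E_z$ be the sum of $\gamma_ie_i$ over the vertices at $z$. Then $sv_z\le CE_z$ and $\sum_zE_z\le2\cE_t\le4\cE_0$. By \eqref{kick}, the increment of $\widehat\cE(u)$ is
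\begin{equation}\label{incr}
-\Re(w_zJ_z)+\bigl(|w_z|^2\Im G_{zz}-\gamma_{z^-}\bigr)v_z+O(\delta^{3/4})E_z,
\end{equation}
where
\[
J_z=\sum_{i,j}\gamma_i\gamma_j\overline{G_{ij}}G_{iz}G_{zj}(u_i-u_j)^2.
\]
The last term in \eqref{incr} accounts for the change in the weight of $z^+$, and for the factor $|1-w_zG_{zz}|^2$ on the edges at $z^-$.

We claim that $|J_z|\le4v_z$. Subtract $\bar u$ from $u$ and expand the square. The mixed term is at most $2v_z$ in modulus, by the norm bound in \eqref{ward}. In the other two terms use $\sum_j\overline{G_{ij}}\gamma_jG_{jz}=\Im G_{iz}$, whose modulus is at most $|G_{iz}|$.

We now apply the Freedman inequality to $\cE_0^{-1/2}\widehat\cE\cE_0^{-1/2}$. By \eqref{w} and the claim, the drift is $C\delta^{3/4}$. The last term in \eqref{incr} has variance $C\delta^{3/2}$. The middle term has variance $CsM^2$, since \eqref{hardy}, applied with \eqref{split}, gives $v_z\le CM^2\cE_0$.

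The matrix of $J_z$ maps $u$ to the charge $f^z_i=2\gamma_iG_{iz}T_{iz}$, where $T_{iz}=\sum_j\gamma_j\overline{G_{ij}}(u_i-u_j)G_{jz}$. By \eqref{ward}, the hypothesis of \eqref{T} holds with $e=e_i$. Also $\|f^z\|_1^2\le C\sum_i\gamma_i|T_{iz}|^2$. So \eqref{split} gives
\[
s\sum_z\cE_0^{-1}(f^z)\le C(\delta+\delta^3)\sum_i\gamma_ie_i\le C\delta\,\cE_0(u).
\]
Thus the first term in \eqref{incr} has variance $C\delta$, and $|\widehat\cE-\cE_0|\prec\delta^{1/2}\cE_0$.

Any function on the current vertices extends to the deleted ones, in reverse order of deletion, so that all recorded squares vanish. Hence $\cE_t^{-1}\le(1+\omega)\cE_0^{-1}$ on charges carried by the current vertices. Together with \eqref{split} and Step 1, this proves claim 2.

The same argument, using only the stopping bounds, gives (R4) on $A_t$ up to a constant factor at all times before stopping. Take $f=s|G_{x\cdot}|^2$ on $A_t$ and use the lower bound on the entries of $\Gamma$. We obtain
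\begin{equation}\label{Q}
\mathcal Q:=s^2\sum_{y,z\in A_t}|G_{xy}|^2|G_{yz}|^2|G_{zx}|^2\le C(\delta^{1/4}\iota_x+\delta^3)\le C\delta^{9/4}.
\end{equation}

\emph{Step 4: fourth moments.} Closing a site only removes a term from $\iota_x$. The part of the increment of $\iota_x$ that is linear in $w_z$ has drift at most $Cs\sum_y|G_{xy}|^3|D_{xy}|$. By H\"older's inequality and \eqref{D}, this is at most $C\iota_x^{3/4}\delta^{3/4}\le C\delta^{9/4}$. Its variance is at most
\[
Cs\sum_z|G_{xz}|^2\Bigl(s\sum_y|G_{xy}|^3|G_{zy}|\Bigr)^2\le C\iota_x\mathcal Q\le C\delta^{17/4}.
\]
The moduli of the remaining parts have a sum over $z$ of at most $C(\mathcal Q+s\delta^4)$. So $\iota_x$ increases by $\prec\delta^{17/8}$.

Claim 1 was proved in Step 1. For claim 3, note that $\iota$ and $W$, computed with the old level, have grown by at most $o(\delta^2)$ and $o(\delta^{1/4})$. A digit round then divides both by four. In a digit round $|G'_{xx}-m'_x|\le|h_x|+\delta$, and in the other rounds $G_{xx}-m_x$ changes by $h_x$. Finally, (R4) with $2\delta$ follows from claim 2.
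\end{proof}

\subsection{Removal of a defect}

Let $\theta=\delta^{1/2}$ and $r=\delta^{-1/400}$, and suppose that $M\le r$. Consider two systems with inverses $G^0$ and $G^1$. The first is $\delta$-regular on $A$. The second is obtained from it by closing at most $r$ sites outside $A$, with arbitrary values of the potential.

The block $(G^1-G^0)_{AA}$ is symmetric and has rank at most $r$. By the Takagi factorisation it equals $\Psi T\Psi^\top$, where $\Psi$ has at most $r$ columns and $s\Psi^*\Psi=1$. Denoting the rows of $\Psi$ by $\Psi_x$, set
\begin{equation}\label{B0}
B_0=\Bigl\{x\in A:\ |\Psi_x|^2+s\sum_{z\in A}|G^0_{xz}|^2|\Psi_z|^2>\theta\Bigr\}.
\end{equation}
By \eqref{ward}, $s|B_0|\le Cr/\theta$.

\begin{proposition}\label{repair}
Let $B_0\subset B\subset A$ and $s|B|\le Cr/\theta$, and close $B$ in both systems. With conditional probability at least $1-Cr^{-1/2}$, the new inverses satisfy
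\begin{equation}\label{succ}
|G^{1\prime}_{xy}-G^{0\prime}_{xy}|\le\theta^{1/3},\qquad x,y\in A\setminus B.
\end{equation}
\end{proposition}

\begin{proof}
Let $U$ be the change of the diagonal on $B$. The new difference is $(1-G^{0\prime}U)(G^1-G^0)(1-UG^{1\prime})$. It is symmetric, so on $A\times A$ it equals $\Psi'T'\Psi'^\top$ for some $T'$, where $\Psi'=(1-G^{0\prime}U)\Psi$. We bound $\Psi'$ and $T'$ in turn.

\emph{The factor $\Psi'$.} Close $B$ in the first system as in the proof of Proposition \ref{round}. Then $\Psi$ evolves into $\Psi'$ by the steps $\Psi_x\mapsto\Psi_x-w_zG_{xz}\Psi_z$. At all times, by (R1) and the bound on the entries,
\[
s\sum_{z\in B}|G_{xz}|^2\le2\delta(s|B|)^{1/2}+2\delta^{4/3}s|B|\le\kappa:=Cr\delta^{3/4},\qquad x\in A.
\]
In particular $\|sG_{BB}\|^2\le s|B|\kappa\le1$.

Let $\psi$ be a linear combination of the columns of $\Psi$ with $s\|1_B\psi\|^2\le1$, and let $\chi$ be its accumulated change. Stop if $s\|1_B\chi\|^2>1$. Before that, $\sqrt s\,1_B\chi$ has drift $C\delta^{3/4}$ and variance $C\kappa$, while $\sqrt s\,1_{A\setminus B}\chi$ has drift and variance $O(1)$. So with overwhelming probability, at all times,
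\begin{equation}\label{chi}
s\|1_B\chi\|^2\prec\kappa,\qquad s\|\chi\|^2\prec1.
\end{equation}
For $x\notin B$ the row $\Psi_x$ has drift $C\delta^{3/4}\sqrt r$. By \eqref{B0} and \eqref{chi}, its variance is $\prec\theta+\delta^{4/3}r+M^2r\kappa\le C\theta$. Hence
\begin{equation}\label{psi}
|\Psi'_x|^2\prec\theta,\qquad x\in A\setminus B.
\end{equation}

Let $\nu=1_B+r^{-2}1_{A\setminus B}$ and $N=s\Psi^*\nu\Psi\ge r^{-2}$. Applying \eqref{chi} to the columns of $\Psi N^{-1/2}$ gives
\[
s\|\nu^{1/2}(\Psi'-\Psi)N^{-1/2}\|^2\prec r(\kappa+r^{-2})=o(1).
\]
So with $F=s\nu\overline\Psi$ the matrix $F^\top\Psi'$ is invertible, and its inverse has norm at most $2r^2$. Therefore
\begin{equation}\label{Tp}
\|T'\|\le4r^4\|F^\top(G^{1\prime}-G^{0\prime})F\|.
\end{equation}

\emph{The factor $T'$.} Fix $f$ supported in $A$ with $\|f\|^2\le4s$. Let $\Phi(t)=f^*G^{\prime}f$, where $G'$ is the new inverse of either system with a constant $t$ added to the potential on $B$. The function $\Phi$ is analytic for $\Im t<0$, with $\Im\Phi\ge0$. For $t_0\le s$ one has $|\Phi(-it_0)|\le Cs/t_0$, because then the damping on $A$ is at least $t_0/2$.

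Let $t$ be an independent Cauchy variable of width $t_0=r^{-5}s\sqrt{\theta/r}$. The function $\Re(\Phi/i)^{1/2}$ is harmonic and at least $|\Phi|^{1/2}/\sqrt2$. Hence $\E_t|\Phi(t)|^{1/2}\le C(s/t_0)^{1/2}$, and $|\Phi(t)|\le r^5s/t_0$ outside an event of probability $Cr^{-5/2}$.

The $\xi_z$ are independent and have Fisher information $O(1/s)$. Adding $t$ to all of them therefore changes their joint law by at most $C|t|\sqrt{|B|/s}$ in total variation. The mean of the minimum of this quantity and $1$ is $O(r^{-5}\log r)$. So the same bound holds for $\Phi(0)$, outside an event of probability $Cr^{-5/2}$.

By polarisation and a union bound over $Cr^2$ vectors $f$, \eqref{Tp} gives $\|T'\|\le Cr^{16}\theta^{-1/2}$ with probability $1-Cr^{-1/2}$. With \eqref{psi}, the left side of \eqref{succ} is then $\prec r^{16}\theta^{1/2}=\theta^{0.42}$.
\end{proof}

\begin{lemma}\label{stab}
Suppose that $G^0,G^1$ are as above, with the first system $2\delta$-regular on $A$, and that $|G^1_{xy}-G^0_{xy}|\le\theta^{1/3}$ on $A\times A$. Then $g^1\le Cg^0$, and the second system is $\delta^{1/16}$-regular on $A$.
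\end{lemma}

\begin{proof}
Write $\mathsf D=G^1-G^0$, and let $S$ be the set of at most $r$ sites at which the systems differ. Outside $S$ they have the same $\gamma$. There $\gamma^{1/2}\mathsf D\gamma^{1/2}$ has norm at most $2$ and rank at most $r$, so
\[
\sum_{x,y\notin S}\gamma_x\gamma_y|\mathsf D_{xy}|^2\le4r.
\]
By \eqref{ward}, $\iota^1\le C\theta^{2/3}$. The matrix $s|\mathsf D_{xy}|^2$ on $A$ has Hilbert--Schmidt norm at most $C\sqrt r\,\theta^{1/3}$. From $2|G^0||\mathsf D|\le\theta^{1/7}|G^0|^2+\theta^{-1/7}|\mathsf D|^2$ we obtain $\|W^1\|\le C\theta^{1/7}$.

Next, $|G^0|^2\le2|G^1|^2+2|\mathsf D|^2$ gives $\cE^0(u)\le2\cE^1(u)+\sum d_xu_x^2$, where
\[
d_x=4\sum_{y\notin S}\gamma_x\gamma_y|\mathsf D_{xy}|^2+\sum_{y\in S}c^0_{xy},\qquad d_x\le Cs,\qquad\|d\|_1\le Cr.
\]
Average the inequality $u_x^2\le2(u_x-u_y)^2+2u_y^2$ over $y$ with the weights $c^1_{xy}/\pi^1_x$. This gives $\sum d_xu_x^2\le C\cE^1(u)+\sum\tilde d_yu_y^2$, where $\|\tilde d\|_1\le Cr$ and
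\[
\tilde d_y\le Cs\sum_xd_x|G^1_{xy}|^2\le Cs\sqrt{r\iota^1}.
\]
By \eqref{hardy} the sum $\sum\tilde d_yu_y^2$ is at most $\frac12\cE^0(u)$. Thus $\cE^0\le C\cE^1$, and Lemma \ref{crit} applies with $\delta^{1/16}=\theta^{1/8}$.
\end{proof}

\section{Multiscale analysis}\label{s5}

\subsection{Locality}

A site $x$ is \emph{$R$-screened with error $\eta$} in a given state if there is $u_x$ supported in $Q(x,R)$ such that
\[
\sum_ye^{|y-x|/R}\,|(\sH u_x-e_x)_y|\le\eta.
\]
This depends only on the state in $Q(x,R)$. In any system containing $Q(x,R)$,
\begin{equation}\label{param}
Ge_x=u_x-G(\sH u_x-e_x).
\end{equation}

Given $s$, let $K=\exp(\log^2s)$. Given also a box of side polynomial in $1/s$, let $\mathcal W$ be the event that $\|H_\Lambda^{-1}\|\le K$ for the restrictions of the true operator to all cubes $\Lambda$ in the box. Wegner's estimate \cite{We81} bounds the expected number of eigenvalues of $H_\Lambda$ in an interval of length $t$ by $C\e^{-3}t|\Lambda|$. So $\mathcal W$ has probability $1-O(s^n)$ for every $n$.

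On $\mathcal W$, \emph{every} state with damping at least $s/2$ at its active sites satisfies $\|\sH_\Lambda^{-1}\|\le K^3$. Indeed, let $\|u\|=1$ and $\|\sH_\Lambda u\|=t\le1$. Then the norm of $u$ on the active sites is at most $\sqrt{2t/s}$, so $1/K\le\|H_\Lambda u\|\le C\sqrt{t/s}$.

\begin{lemma}\label{screen}
Let $J$ be a constant and $|\log s|^3\le R\le s^{-1/10}$. Suppose that $\mathcal W$ holds. Suppose also that, in a state with levels at least $s$, all sites of a cube $\Omega$ in the box, outside $J$ cubes of side $R$, are $R$-screened with error $K^{-10}$. Change the diagonal at active sites by bounded amounts, keeping the damping at least $s/2$, and then close at most $s^{-2}$ sites. Then all sites of $\Omega$ at distance at least $s^{-10}$ from its boundary are $s^{-9}$-screened with error $e^{-1/s}$.
\end{lemma}

\begin{proof}
We use two observations, both at a sufficient distance from the boundary.

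(a) If all sites outside $J'$ cubes of side $R$ are $R$-screened with error $K^{-10}$, then every site $x$ is $R'$-screened with error $1/2$, where $R'=CJ'R$. To see this, choose a cube $\Lambda$ about $x$, of radius between $R'/4$ and $R'/2$, with no exceptional site within distance $R$ of its boundary. Let $u=\sH_\Lambda^{-1}e_x$. Then $\sH u-e_x$ vanishes in $\Lambda$ and is $O(K^3e^{-c\dist(y,\Lambda)})$ outside. Subtract from $u$ the corresponding multiples of the $u_y$ with $\dist(y,\Lambda)\le R$. This leaves an error of at most $K^4(K^{-10}+e^{-cR})$.

(b) If all sites of a region are $R'$-screened with error $1/2$, then $|G_{xy}|\le CK^3e^{-\varphi(x)}$, where $R'\varphi(x)$ is the smaller of $|x-y|$ and the distance from $x$ to the complement of the region. This follows by applying \eqref{param} at a maximum point of $e^{\varphi(x)}|G_{xy}|$.

Apply (a) and (b) to the original state. Fix $x$, let $S$ be the set of active sites in $Q(x,s^{-6})$, and let $U$ be the change of the diagonal on $S$. Since also $\|G_{SS}\|\le2/s$, we have $|G_{yy'}|\le Cs^{-1}\exp(-s^{1/5}|y-y'|)$ on $S$.

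Let $G'$ be the inverse after adding $U$. The matrix $X=1+UG_{SS}$ has inverse $1-UG'_{SS}$, of norm at most $C/s$. Conjugation by $e^{s^3\varphi}$, with $\varphi$ 1-Lipschitz, changes $X$ by $O(s^{6/5})$. So the entries of $X^{-1}$ decay at rate $s^3$. Hence $G'=G-G_{\cdot S}X^{-1}UG_{S\cdot}$ satisfies $|G'_{xy}|\le K^Ce^{-s^3|x-y|}$ for $|x-y|\le s^{-6}$. Truncating $G'e_x$ shows that $x$ is $s^{-5}$-screened with error $e^{-1/s}$.

Closing $s^{-2}$ sites spoils this only within distance $s^{-5}$ of them. Apply (a) and (b) again, now with $R'=Cs^{-7}$, and truncate at radius $s^{-9}$.
\end{proof}

Consider a site $x$ that is screened with error $e^{-1/s}$, on the event $\mathcal W$. By \eqref{param}, the row $G_{x\cdot}$ is smaller than any power of $s$ outside the screening cube. Up to errors of this size, it depends neither on the state outside that cube nor on the cube defining the system. We call such errors \emph{negligible}. All our inequalities have room to absorb them, and in all cases $\cE$ is bounded below by a power of $s$.

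\subsection{Good cubes}

Let $s_{k+1}$ be the largest number of the form $4^{-n}s_0$ not exceeding $s_k^N$, and put
\[
a=10^{-3},\qquad\rho_k=s_k^{-9},\qquad L_k=\lceil\rho_k^{C_1}\rceil.
\]
The constants are chosen in the order $C_1$, $N$, $J=3N$, $n_*$, $q$, each large in terms of the previous ones. Only then is $\e$ taken small. We partition $\Z^3$ into \emph{$k$-cubes} of side $L_k$. For a cube $Q$, we write $nQ$ for the concentric cube $n$ times larger.

We shall construct states $\sigma_k$ whose active sites all have level $s_k$. A $k$-cube $Q$ is \emph{good} if the following conditions hold in $\sigma_k$. The last two refer to the system on $9Q$, with $A$ the set of active sites of $3Q$.
\begin{enumerate}
\item[(G1)] Every site of $3Q$ is $\rho_k$-screened with error $e^{-1/s_k}$, and lies within distance $\rho_k$ of an active site.
\item[(G2)] The quantities $\iota$, $\|W\|$ and $\max_A|G_{xx}-m_x|$ are at most $s_k^a$, and $\max_{A\times A}|G-G^\circ|\le\frac14-s_k^{a/20}$.
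\item[(G3)] $g\le C_*s_k^{-1}+s_k^{-1/10}(-\Delta)^{-1}$, where $C_*$ is a large constant independent of $k$.
\end{enumerate}
Otherwise $Q$ is \emph{bad}. The next lemma assembles good cubes into a much larger regular system.

\begin{lemma}\label{glue}
Let $Q$ be a $(k+1)$-cube, and let $\mathcal W$ hold in $11Q$ with $s=s_{k+1}$. Let $A$ be the set of active sites of $\sigma_k$ in $7Q$ at distance more than $10L_k$ from all bad $k$-cubes. Then the system on $9Q$ satisfies the hypotheses of Lemma \ref{crit} with $\delta=s_k^{a/5}$, and
\begin{equation}\label{crude}
g\le\rho_k^{C_0}(-\Delta)^{-1},
\end{equation}
where $C_0$ does not depend on $C_1$ or $N$.
\end{lemma}

\begin{proof}
We drop the index $k$. Near $A$ the inverse agrees with the inverses of the good cubes up to negligible errors. So (G2) gives the required bounds on $\iota$, $G_{xx}-m_x$ and, by bounded overlap, $W$. It remains to estimate $g$.

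\emph{Connectivity.} Call two active sites neighbours if they are within distance $3\rho$. By duality, (G3) says that any $u$ supported on the active sites of the tripled good cube equals $u'+\phi$ there, with $C_*^{-1}s\|u'\|^2+s^{1/10}\|\nabla\phi\|^2\le\cE(u)$. Consequently
\begin{equation}\label{gard}
\sum_{x,y\text{ neighbours}}(u_x-u_y)^2\le\rho^C\cE(u).
\end{equation}
Let $R_0=\rho^{C_2}$ with $C_2$ large, and $R_*=4^{15}R_0$. We claim that any two neighbours $x_0,y_0$ near $A$ are joined within $Q(x_0,R_*)$ by a path whose edges have $c_{xy}\ge R_*^{-10}$.

Suppose not, and let $X$ be the component of $x_0$ in this graph. Let $n(R)\ge1$ be the number of pairs of neighbours in $Q(x_0,R)$ that are separated by $X$, where $R\ge R_0$. Let $X'$ be whichever of $X$ and its complement has fewer active sites in $Q(x_0,3R)$. Colour each lattice site as its nearest active site. The isoperimetric inequality in a cube then shows that $X'$ has at most $\rho^CRn(4R)$ sites in $Q(x_0,3R)$.

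Apply \eqref{gard} to $u=\chi1_{X'}$, where $\chi$ equals $1$ on $Q(x_0,R)$, vanishes outside $Q(x_0,2R)$ and is $R^{-1}$-Lipschitz. Edges longer than $\rho$ are negligible, and the edges leaving $X'$ contribute $O(R_*^{-4})$ to $\cE(u)$. Therefore $n(R)\le\frac12+\rho^CR^{-1}n(4R)$. For large $C_2$ this gives $n(4R)\ge R_0^{1/2}n(R)$. After fourteen steps $n(R_*/4)\ge R_0^7$, which exceeds the number of pairs. This proves the claim.

Given $u$ supported in $A$, let $\phi(y)$ be its value at the active site nearest to $y$, if that site is within distance $\rho$, and zero otherwise. Summing along the paths just found gives $\|\nabla\phi\|^2\le\rho^{C_0}\cE(u)$. As $\phi=u$ on $A$, this proves \eqref{crude}.

\emph{The finer bound.} By \eqref{crude} and the Sobolev inequality, $\|u\|_6^2\le C\rho^{C_0}\cE(u)$. Nash's argument \cite{Na58} then bounds the entries of $e^{-t\cE}$ by $(C\rho^{C_0}/t)^{3/2}$. With $\mu=\rho^2L^{-2}$ we have
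\[
g\le e(\cE+\mu)^{-1}+\int_{1/\mu}^\infty e^{-t\cE}dt,
\]
and for large $C_1$ the entries of the integral are at most $s$.

Take $C/L$-Lipschitz functions $\chi_P$, supported in $3P$ for the $k$-cubes $P$, with $\sum\chi_P^2=1$. Then $\sum\cE(\chi_Pu)\le\cE(u)+C\mu\|u\|^2$. By the Cauchy--Schwarz inequality, $(\cE+\mu)^{-1}(f)\le C\sum g_P(\chi_Pf)$, where $g_P$ is the form in (G3). Now (G3) and \eqref{sob} with $t=1$ give $g(f)\le Cs^{-1}\|f\|^2+s^{1/3}\|f\|_1^2$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{ind}
There are states $\sigma_k$, $k\ge0$, in which each $k$-cube is bad with probability at most $L_{k+1}^{-6}$, and each site is active with probability at least $\varrho/2$.
\end{proposition}

\begin{proof}
We also show that the state and the goodness of a $k$-cube depend only on the variables within distance $L_k^2/10$ of it.

\emph{The case $k=0$.} Let $\sigma_0$ be the result of the first round on all of $\Z^3$, and fix a $0$-cube $Q$. Except with probability $O(\e^n)$ for every $n$, each cube of side $\ell=\lceil|\log\e|\rceil$ in $11Q$ contains a site of type 1. The Poincar\'e inequality then bounds $\|u\|^2$ by $C\ell^6$ times the sum of $\|\nabla u\|^2$ and the squared norm of $u$ on these sites. Since $\Re\sH\ge c\e(-\Delta)-C\e^3$, we obtain $|\langle u,\sH u\rangle|\ge s_0\ell^{-7}\|u\|^2$. This holds whether the first round has been performed on all sites, on some or on none. Conjugating by exponential weights shows that all sites of $8Q$ are screened as required in (G1), in each of these states.

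By Lemmas \ref{init} and \ref{crit}, the initial system on $9Q$ is $s_*^{1/100}$-regular on $7Q$. Apply Proposition \ref{round} to the first round on $7Q$. The updates outside $7Q$ have a negligible effect on $3Q$. So (G2) and (G3) hold with overwhelming probability.

\emph{Construction of $\sigma_{k+1}$.} Write $s=s_{k+1}$ and $\rho=\rho_{k+1}$. Let $D$ be the set of active sites within distance $10L_k$ of a bad $k$-cube. For a $(k+1)$-cube $Q$, the \emph{current region} is $7Q$ at the start, and shrinks by $\rho$ on all sides after each round.
\begin{enumerate}
\item Perform digit rounds on all active sites outside $D$ until their level is $s$. For $m'_x$ take the entry $G_{xx}$ of the system on $Q(x,\rho)$. If it is undefined, or is not within $1/2$ of $m^\circ$, take $m^\circ$.
\item Close $D$. Keep also the \emph{reference state}, in which $D$ is left as it was.
\item Make $n_*$ \emph{attempts}, numbered $j=0,\dots,n_*-1$. In the $j$th attempt each $(k+1)$-cube $Q$ forms the set \eqref{B0}, with $\delta=2^js^{1/12}$, for the reference and actual systems on $9Q$ and the active sites of its current region. If \eqref{B0} is undefined or violates the bound $s|B_0|\le Cr/\theta$, it takes the empty set. The union of these sets is closed in both states.
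\end{enumerate}
The range of dependence grows by $O(L_{k+1})$, as required. A site is closed only if there is a bad $k$-cube within distance $20L_{k+1}$. Since $\sum_kL_{k+1}^{-3}$ is small, the claim on active sites follows from the one on bad cubes.

\emph{The regular event.} Fix $Q$. Bad $k$-cubes at distance more than $L_k^2$ from one another are independent. So, outside an event of probability $(CL_{k+1}^{-3})^J$, those meeting $11Q$ are covered by $J$ cubes of side $CL_k^2$. Assume this, and assume $\mathcal W$ in $11Q$. For large $N$ we have $M+|D\cap9Q|\le s^{-1/5000}\le r$, and at most $s^{-2}$ sites of $9Q$ are closed in steps 2 and 3.

By Lemma \ref{screen}, all sites of $8Q$ are $\rho$-screened with error $e^{-1/s}$ in every state that occurs, even if a round is performed only in part. This gives (G1) for $\sigma_{k+1}$, since each cube of side $\rho$ contains far more than $s^{-2}$ active sites of $\sigma_k$. It also shows that $m_x'$ agrees with $G_{xx}$ in the system on $9Q$, up to a negligible error.

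We may therefore analyse each round as follows. First perform it on the set $A$ of active sites in the current region and outside $D$. Then perform it elsewhere, which has a negligible effect on the next region. There are $O(|\log s|)$ rounds, so the region always contains $5Q$. All conditional probability estimates below are applied on events determined by the variables already revealed. The event $\mathcal W$ is used only in deterministic implications.

\emph{The digit rounds.} At a level $t\in[s,s_k]$ put
\[
\delta(t)=\min\bigl(s_k^{a/5},\ \rho_k^{C_0}t^{1/10}\bigr).
\]
We show that the system is $\delta(t)$-regular. At $t=s_k$ this is Lemma \ref{glue}. Since $\delta(t/4)\ge\frac45\delta(t)$, Proposition \ref{round} propagates (R1)--(R3).

For (R4) we iterate claim 2 of that proposition. The errors $\delta(t)^{2/5}/t$ grow geometrically, and the product of the factors $1+\omega$ is at most $2$. So if $\Gamma^*$ is any non-negative form that majorises $\Gamma$ at the level $s_k$, then at the level $t$
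\begin{equation}\label{iter}
\Gamma(f)\le2\Gamma^*(f)+C\delta(t)^{2/5}t^{-1}\|f\|^2.
\end{equation}
While $\delta(t)=s_k^{a/5}$, take $\Gamma^*$ from \eqref{slack}. Afterwards take it from \eqref{crude}. Then \eqref{sob} bounds $\Gamma^*(f)$ by $\delta^{1/2}t^{-1}\|f\|^2+C\delta^{19/4}\|f\|_1^2$, with $\delta=\delta(t)$. In both cases (R4) follows.

For large $N$ the final system is thus $s^{1/12}$-regular, and
\begin{equation}\label{gfin}
g\le Cs^{-1}+2\rho_k^{C_0}(-\Delta)^{-1}.
\end{equation}

\emph{The attempts.} The set closed within the current region contains the set $B_0$ formed by $Q$. It is covered by boundedly many such sets, so Proposition \ref{repair} applies. By Proposition \ref{round}, each attempt at most doubles the regularity parameter of the reference system. Until \eqref{succ} first occurs, each attempt achieves it with conditional probability at least $1-Cs^{1/10000}$.

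Once \eqref{succ} has occurred, Lemma \ref{stab} shows that the actual system is $Cs^{1/192}$-regular and satisfies \eqref{gfin} up to a constant factor. The remaining attempts are closing rounds for the actual system, and Proposition \ref{round} applies to it directly. At the end it is $s^{1/200}$-regular, which gives the first part of (G2). Also (G3) holds, with a constant $C_*$ that does not depend on the one at the previous scale.

Over the whole construction, the entries of $G$ change by at most $s_k^{a/10}$. At the start they satisfy the second part of (G2) at scale $k$, up to negligible errors. For distant pairs this is because both $G$ and $G^\circ$ are negligible. This gives the second part of (G2) at scale $k+1$, and also the last condition in \eqref{stand} at all times. The other two conditions in \eqref{stand} hold for large $q$, because every parameter used lies between $t^{1/10}$ and $s_k^{a/5}$, where $t$ is the current level.

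Altogether $Q$ is bad with probability at most $(CL_{k+1}^{-3})^{3N}+Cs^{n_*/10000}+O(s^n)$, for every $n$. For large $n_*$ this is less than $L_{k+2}^{-6}$.
\end{proof}

\section{Absolute continuity of spectrum}\label{s6}

In this section $\e$ is fixed, and constants may depend on it. We first return from states to the true operator.

\begin{proposition}\label{pos}
For each $\lambda\in I$ there is $c_1>0$ such that, with $\eta_k=s_k^2$ and for all large $k$,
\[
P\bigl(\Im(H-i\eta_k)^{-1}_{00}\ge c_1\bigr)\ge\varrho/8.
\]
\end{proposition}

\begin{proof}
Let $Q$ be a $(k+1)$-cube, $\Lambda=7Q$ and $\eta=\eta_k$, and let $A$ be the set of active sites of $\sigma_k$ in $\Lambda$. With probability tending to one, $\mathcal W$ holds and no bad $k$-cube meets $11Q$.

On $A$, write $s_km_x=s_k(m_x-i\eta/s_k)+i\eta$, and regard $\eta$ as fixed damping. The operator is unchanged, and $m_x$ and $\gamma_x$ change by relative amounts $O(s_k)$. So the conclusions of Lemma \ref{glue} persist, up to factors $1+O(s_k)$. Perform digit rounds on $A$, with $m'_x=G_{xx}$, down to the level $s_{k+1}$. As in the proof of Proposition \ref{ind}, with probability tending to one we end with $\Im G_{xx}\ge2/3$ on $A$.

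Now insert the true potential on $A$ and delete the terms $s_{k+1}m_x$. Since $\|G_{AA}\|\le1/\eta$, this changes $G_{AA}$ by $O(s_{k+1}^{1/2}\eta^{-2})=o(1)$. By Lemma \ref{screen} we may then restrict to $\Lambda$. Thus, on an event $\mathcal G$ of probability tending to one, the matrix $G^A=(H_\Lambda-i\eta1_A)^{-1}$ satisfies $\Im G^A_{xx}\ge1/2$ for $x\in A\cap5Q$.

We compare $G^A$ with $G^\eta=(H_\Lambda-i\eta)^{-1}$, using
\[
\mathsf D:=G^A-G^\eta=-i\eta G^\eta1_{\Lambda\setminus A}G^A.
\]
Fix a small $\kappa>0$. Let $\Pi$ be the projection in $\ell^2(A)$ onto the right singular vectors of $G^A1_A$ with singular values above $1/(\kappa\eta)$. For $v$ in its range, $u=G^Av$ satisfies $\|H_\Lambda u\|\le2\|v\|\le2\kappa\eta\|u\|$. So the rank of $\Pi$ is at most the number $n$ of eigenvalues of $H_\Lambda$ in $[-2\kappa\eta,2\kappa\eta]$. As $\|\mathsf D_{AA}\|\le2/\eta$, the trace norm of $1_A\mathsf D\Pi$ is at most $2n/\eta$.

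On the other hand, $G^A(1_A-\Pi)=G^\eta(1-i\eta1_{\Lambda\setminus A}G^A)(1_A-\Pi)$ has Hilbert--Schmidt norm at most $2\kappa^{-1}\|G^\eta\|_{\rm HS}$. Recall that $\eta\|G^\eta e_x\|^2=\Im G^\eta_{xx}$. Let $X$ be the set of $x\in A\cap5Q$ with $\Im G^\eta_{xx}\le2c_1\le1/4$. On $\mathcal G$ the Cauchy--Schwarz inequality gives
\[
\frac{|X|}4\le\sum_{x\in X}|\mathsf D_{xx}|\le\frac{2n}\eta+\frac2\kappa\bigl(2c_1|\Lambda|\tr\Im G^\eta\bigr)^{1/2}.
\]
The right side involves only the true operator. By Wegner's estimate its mean is at most $C(\kappa+\sqrt{c_1}/\kappa)|\Lambda|$.

Choose $\kappa$ and then $c_1$ small. Since $\E|A\cap5Q|\ge\varrho|5Q|/2$, the expected proportion of $x\in5Q$ with $\Im G^\eta_{xx}>2c_1$ is at least $\varrho/8$. As $L_{k+1}\gg\eta^{-2}$, exponential decay of the resolvent lets us replace $\Lambda$ by $\Z^3$, with error $o(1)$. Stationarity completes the proof.
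\end{proof}

The remaining steps are rank-one arguments of the kind used in \cite{SW86,JL00,OAI26}, adapted to a potential that depends on the spectral parameter.

\begin{proof}[Proof of Theorem \ref{main}]
Assumption \ref{ass} persists on a slightly larger interval, so we may disregard the endpoints of $I$. Let $G(z)=H(z)^{-1}$, in the normalisation of Lemma \ref{red}. Then $G_{xx}$ is the Stieltjes transform of a multiple $\mu_x$ of the spectral measure of $f_x$.

Each $G_{xy}$ extends to a linear combination of Herglotz functions. It is not identically zero, because $(\cA^\e+1)^{-1}$ improves positivity. By Fubini's theorem, for almost every $\lambda\in I$ all boundary values $G_{xy}(\lambda+i0)$ almost surely exist and are finite and non-zero. Fix such a $\lambda$.

The operators $H(\lambda+i\eta)$ and $H(\lambda)-i\eta$ differ by $O(\eta)$, and both have inverses of norm $O(1/\eta)$. So the two inverses applied to $e_0$ have comparable norms. By Lemma \ref{red},
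\[
\Im G_{00}(\lambda+i\eta)\ge c\eta\|G(\lambda+i\eta)e_0\|^2\ge c\Im(H(\lambda)-i\eta)^{-1}_{00}.
\]
Proposition \ref{pos} now shows that $\Im G_{00}(\lambda+i0)>0$ with positive probability. By ergodicity, almost surely $\Im G_{yy}(\lambda+i0)>0$ for some $y$.

Suppose that at $\lambda+i0$ one has $\Im G_{yy}>0$ and $\Im G_{xx}=0$. Since $\Im G\ge0$, the non-zero number $G_{xy}$ is real. Changing $r_y$ changes the potential at $y$ by a real $t\neq0$, and replaces $G_{xx}$ by $G_{xx}-G_{xy}^2/(t^{-1}+G_{yy})$. This has positive imaginary part. So, given the other variables, at most one value of $r_y$ leads to the supposed situation. It follows that almost surely $\Im G_{xx}(\lambda+i0)>0$ for all $x$ and almost every $\lambda\in I$. In particular $I\subset\Sp\cA^\e$.

Finally, fix $x$. By \eqref{Hz},
\[
G_{xx}(z)^{-1}=F(z)-\e^2\bigl(z|Y_2|+b(r_x,z)\bigr),
\]
where $F$ does not depend on $r_x$ and $\Im F\le0$. Let $\mathcal N$ be the set of $\lambda\in I$ at which $F$ has no finite non-real boundary value. It does not depend on $r_x$, and we have just shown that it is almost surely a null set. The singular part of $\mu_x$ is carried by the points where $\Im G_{xx}\to\infty$, and within $I$ these lie in $\mathcal N$.

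For small $\Im z$ one has $\Im(z|Y_2|+b)\asymp\Im z$ and $|\partial_r\Re b|\ge c$. Hence the integral of $\Im G_{xx}(z)$ over $r_x$ is bounded uniformly in $z$. So the average of $\mu_x$ over $r_x$ is absolutely continuous on $I$, and $\mu_x(\mathcal N)=0$ almost surely. Thus every $\mu_x$ is absolutely continuous on $I$, and claim 2 of Lemma \ref{red} completes the proof.
\end{proof}

\section{Spectrum of the composite: examples}\label{s7}

\subsection{The first band}

Let $\nu_j$ and $\varphi_j$ be the Dirichlet eigenvalues and orthonormal eigenfunctions of $Y_1$. By scaling,
\[
b(r,\lambda)=\lambda^2\sum_j\frac{r^5}{\nu_j-\lambda r^2}\Bigl(\int_{Y_1}\varphi_j\Bigr)^2.
\]
For $0<\lambda<\nu_1r_2^{-2}$ every term is non-negative and non-decreasing in $r$, and the first is positive with positive derivative. So for any shape $Y_1$, Theorem \ref{main} applies to every compact interval in $(0,\nu_1r_2^{-2})$, that is, below the first resonance.

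\subsection{Spherical inclusions}

Let $Y_1$ be the unit ball and $\lambda=k^2$. Then
\[
b=4\pi r(1-kr\cot kr)-\tfrac{4\pi}3k^2r^3,\qquad\partial_rb=4\pi(1-kr\cot kr)^2.
\]
Assumption \ref{ass} therefore holds on compact intervals in $\{\beta>0\}\setminus\Sigma$ on which $\tan kr\ne kr$ for all $r\in[r_1,r_2]$. In particular it holds away from $\Sigma$ whenever
\[
\bigl(n+\tfrac12\bigr)\pi/r_1\le k<(n+1)\pi/r_2
\]
for an integer $n\ge0$, because then $\cot kr\le0$. When $r_2/r_1$ is close to $1$, this gives intervals of purely absolutely continuous spectrum in any prescribed number of bands.

\begin{thebibliography}{ALMQV26}
\bibitem[AFJQU26]{AFJQU26} H. Ammari, X. Fu, W. Jing, J. Qiu, and A. Uhlmann. Anderson localisation in infinite and finite resonator crystals with long-range interactions. arXiv:2611.03286 (2026).
\bibitem[ALMQV26]{ALMQV26} H. Ammari, B. Li, B. Miao, J. Qiu, and L. Vrabac. Waveguiding in systems of high contrast resonators: theory and fast computations. arXiv:2608.26906 (2026).
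\bibitem[BDH25]{BDH25} A. Black, R. Drogin, and F. Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468 (2025).
\bibitem[BDG25]{BDG25} E. Bonhomme, M. Duerinckx, and A. Gloria. Homogenization of the stochastic double-porosity model. arXiv:2502.02847 (2025).
\bibitem[CT25]{CT25} M. Capoferri and M. T\"aufer. Anderson localization in high-contrast media with random spherical inclusions. arXiv:2512.02568 (2025).
\bibitem[CCV19]{CCV19} M. Cherdantsev, K. Cherednichenko, and I. Vel\v{c}i\'c. Stochastic homogenisation of high-contrast media. {\em Appl. Anal.} {\bf 98}, 91--117 (2019).
\bibitem[CCV21]{CCV21} M. Cherdantsev, K. Cherednichenko, and I. Vel\v{c}i\'c. High-contrast random composites: homogenisation framework and new spectral phenomena. arXiv:2110.00395 (2021).
\bibitem[vDK89]{vDK89} H. von Dreifus and A. Klein. A new proof of localization in the Anderson tight binding model. {\em Comm. Math. Phys.} {\bf 124}, 285--299 (1989).
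\bibitem[ESY07]{ESY07} L. Erd\H{o}s, M. Salmhofer, and H.-T. Yau. Quantum diffusion for the Anderson model in the scaling limit. {\em Ann. Henri Poincar\'e} {\bf 8}, 621--685 (2007).
\bibitem[JL00]{JL00} V. Jak\v{s}i\'c and Y. Last. Spectral structure of Anderson type Hamiltonians. {\em Invent. Math.} {\bf 141}, 561--577 (2000).
\bibitem[KS16]{KS16} R. Kyng and S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. {\em Proc. 57th IEEE FOCS}, 573--582 (2016).
\bibitem[Na58]{Na58} J. Nash. Continuity of solutions of parabolic and elliptic equations. {\em Amer. J. Math.} {\bf 80}, 931--954 (1958).
\bibitem[OAI26]{OAI26} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math (2026).
\bibitem[SW86]{SW86} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. {\em Comm. Pure Appl. Math.} {\bf 39}, 75--90 (1986).
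\bibitem[Tr11]{Tr11} J. A. Tropp. Freedman's inequality for matrix martingales. {\em Electron. Commun. Probab.} {\bf 16}, 262--270 (2011).
\bibitem[We81]{We81} F. Wegner. Bounds on the density of states in disordered systems. {\em Z. Phys. B} {\bf 44}, 9--15 (1981).
\bibitem[Zh00]{Zh00} V. V. Zhikov. On an extension of the method of two-scale convergence and its applications. {\em Sb. Math.} {\bf 191}, 973--1014 (2000).
\end{thebibliography}
\end{document}
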